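# Twists and Module Categories of Braided Drinfeld Doubles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Laugwitz proved that the braided Heisenberg double is a 2-cocycle twist of the braided Drinfeld double, so that its modules form a module category over the modules of the latter. We prove two converses. First, every twist of a locally finite braided Drinfeld double is glued from twists of its two halves along a skew pairing. Second, over any finite-dimensional pointed Hopf algebra with abelian group, in characteristic zero, every indecomposable exact module category comes from a partial twist by a sequence of reflections, in an essentially unique way. This yields an explicit list, without repetitions, of all such module categories over the small quantum group of any simple Lie algebra at a root of unity of odd order greater than 7 (prime to 3 in type $G_2$).

## 1. Introduction

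### 1.1. Motivation

Lu [Lu] showed that the Heisenberg double of a finite-dimensional Hopf algebra is a 2-cocycle twist of its Drinfeld double. Laugwitz [La1, Corollary 3.8.5] extended this to dually paired Hopf algebras $C,B$ in the modules over a quasitriangular Hopf algebra $H$: the algebra $\operatorname{Heis}_H(C,B)$ is a twist of $\operatorname{Drin}_H(C,B)$, which is Majid's double bosonization [Maj]. In particular, modules over the Drinfeld double act on modules over the Heisenberg double. This exhibits one twist and one module category. Our aim is to find all of them.

The small quantum group $u_q(\mathfrak g)$ shows what to expect. In the generators $x_i=E_i$ and $y_i=(q_i^{-1}-q_i)F_iK_i$, its cross relation is
$$x_iy_j-q^{-(\alpha_i,\alpha_j)}y_jx_i=\delta_{ij}(1-K_i^2).\tag{1.1}$$
In the Heisenberg double the right hand side is $\delta_{ij}$. One can vary this right hand side further, deform the nilpotency relations, and replace the Cartan part by a twisted group algebra of a subgroup. We show that these operations, followed by Weyl group reflections, produce every exact indecomposable module category.

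Several results on twists precede ours. Laugwitz [La2] constructs a cocycle on $\operatorname{Drin}_H(C,B)$ from a cocycle on $B$ and one on $C$. Schauenburg [Sch2] classifies the twists of ordinary doubles, which is the case $H=k$, and treats $u_q(\mathfrak{sl}_2)$ as a quotient of such a double. Bichon and García Iglesias [BG] extend his work to bicrossed products, and Masuoka [Mas] treats $U_q(\mathfrak g)$.

Less is known about module categories. They are related to balanced bimodule categories in [La3], and to comodule algebras in [AM]. Classifications exist for Taft algebras and supergroups [EO], and for the graded version of $u_q(\mathfrak{sl}_2)$ and related examples [Mo]. Nakamura, Shibata and Shimizu [NSS] recently gave the list for $u_q(\mathfrak{sl}_2)$ itself. Mombelli [Mo] suggested $u_q(\mathfrak{sl}_n)$ as a next case. We know of no earlier classification for a simple Lie algebra of rank greater than one.

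### 1.2. Summary

The first result contains the twisting theorem as its simplest case. It assumes that $B$ is a locally finite $H$-module. It does not assume finite dimension, semisimplicity or a nondegenerate pairing.

**Theorem A** (Theorem 2.3.2). *The Galois objects of $\operatorname{Drin}_H(C,B)$, which include its 2-cocycle twists, correspond bijectively to data consisting of a Galois object for each half of the double, an identification of their Cartan parts, and a skew pairing between the twisted halves with prescribed values on the Cartan parts. The Heisenberg double is the datum in which both halves are untwisted and the pairing vanishes on the augmentation ideal of $B$.*

The next two results hold over an algebraically closed field of characteristic zero.

**Theorem B** (Theorem 3.5.1). *Let $D$ be a finite-dimensional pointed Hopf algebra with abelian group $\Gamma$, for instance the braided Drinfeld double over $k\Gamma$ of a finite-dimensional Nichols algebra of diagonal type. The indecomposable exact module categories over $D\text{-}\mathbf{Mod}$ correspond bijectively to pairs consisting of a chamber of the Weyl groupoid and a $\Gamma$-conjugacy class of admissible partial twists over that chamber.*

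A partial twist is a cocycle twist whose Cartan part may be smaller than $k\Gamma$. Admissibility is a positivity condition on the degrees of its deformed relations.

**Theorem C** (Theorem 4.1.2, Corollary 4.2.1). *The admissible partial twists are given explicitly by generators, relations and free parameters in two cases: when all prime divisors of $|\Gamma|$ exceed 7, and when $D=u_q(\mathfrak g)$ with $q$ of odd order greater than 7, prime to 3 in type $G_2$.*

We do not list the partial twists by parameters outside the Cartan type setting of Section 4, and we do not decide which of the module categories are fiber functors. Quasi-Hopf algebras are not treated.

### 1.3. Hints on Reading this Paper

Section 2 proves Theorem A by passing from an ordinary double to a quotient, as in [Sch2] and [Gü]. Sections 3 and 4 can be read without it.

Several ideas in those sections are borrowed. Filtering comodule algebras is Mombelli's method [Mo]. Reflections of Nichols algebras are known to induce Morita equivalences [HS2, BLS, LP], and we prove the graded form that we need. Heckenberger and Schneider [HS1] used reflections to classify graded coideal subalgebras. The shape of the answer was suggested by the classification of Lagrangian subalgebras of $\mathfrak g\oplus\mathfrak g$ [Ka, EL]. The new step is to reflect filtered comodule algebras, and to show by a degree argument that this can be undone in exactly one way.

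### 1.4. Some Notational Conventions

We work over a field $k$, with Hopf algebras whose antipode is bijective. Comodule algebras are left comodule algebras, with coaction $\delta(x)=x_{(-1)}\otimes x_{(0)}$. The twist $D_\sigma$ by a right 2-cocycle has product $x_{(1)}y_{(1)}\sigma(x_{(2)},y_{(2)})$. From Section 3 on, $k$ is algebraically closed of characteristic zero, and modules and comodules are finite-dimensional. Exact module categories are understood as in [EO].

## 2. Twists of Braided Drinfeld Doubles

We present the braided double as an ordinary double with two Hopf subalgebras identified. We then determine which Galois objects survive the identification.

### 2.1. Galois Objects and Skew Pairings

A *$P$-Galois object* is a nonzero $P$-comodule algebra $X$ for which the map $X\otimes X\to P\otimes X$, $x\otimes x'\mapsto x_{(-1)}\otimes x_{(0)}x'$, is bijective. The 2-cocycle twists are the Galois objects isomorphic to $P$ as comodules. If $P$ is finite-dimensional, there are no others.

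We use the following facts [Sch1]. Morphisms of Galois objects are bijective. There is a Hopf algebra $P^X$, coacting by $x\mapsto x_{(0)}\otimes x_{(1)}$, which makes $X$ bi-Galois. For a Hopf map $A\to P$, the *pullback* $T=A\square_PX$ is $A$-Galois, and the algebra map $T\to X$ intertwines the right coactions through a Hopf map $A^T\to P^X$.

A *skew pairing* is a linear form $\tau\colon Q\otimes P\to k$ with $\tau(1,-)=\varepsilon$, $\tau(-,1)=\varepsilon$ and
$$\tau(yy',x)=\tau(y,x_{(1)})\tau(y',x_{(2)}),\qquad \tau(y,xx')=\tau(y_{(1)},x')\tau(y_{(2)},x).$$
Fix a skew pairing $\tau_0$. The double $P\bowtie Q$ is generated by the Hopf subalgebras $P$ and $Q$, subject to
$$\tau_0(y_{(1)},x_{(1)})\,y_{(2)}x_{(2)}=x_{(1)}y_{(1)}\,\tau_0(y_{(2)},x_{(2)}).\tag{2.1}$$
For Galois objects $X$ of $P$ and $Y$ of $Q$, and a linear form $\tau$ on $Q^Y\otimes P^X$, consider the relation
$$\tau_0(y_{(-1)},x_{(-1)})\,y_{(0)}x_{(0)}=x_{(0)}y_{(0)}\,\tau(y_{(1)},x_{(1)}),\qquad x\in X,\ y\in Y.\tag{2.2}$$
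Schauenburg's theorem [Sch2] says the following. If $\tau$ is a skew pairing, then (2.2) defines a $(P\bowtie Q)$-Galois object on $X\otimes Y$. Every $(P\bowtie Q)$-Galois object has this form, with $X$ and $Y$ its pullbacks.

**Lemma 2.1.1.** *Let $P\to G\leftarrow Q$ be Hopf maps such that (2.1) holds in $G$. Let $Z$ be $G$-Galois, with pullbacks $X$ and $Y$. There is a unique linear form $\tau$ for which (2.2) holds in $Z$, and it is a skew pairing.*

*Proof.* For existence, apply Schauenburg's theorem to the pullback of $Z$ along $P\bowtie Q\to G$. The difference $f$ of two solutions satisfies $x'x_{(0)}y_{(0)}y'f(y_{(1)},x_{(1)})=0$ in $Z$ for all $x,x'\in X$ and $y,y'\in Y$. The right Galois maps $x'\otimes x\mapsto x'x_{(0)}\otimes x_{(1)}$ and $y\otimes y'\mapsto y_{(0)}y'\otimes y_{(1)}$ are surjective, so $f=0$. ∎

### 2.2. The Braided Double as a Quotient

**Setting 2.2.1.** We are given a skew pairing $\tau_0\colon Q\otimes P\to k$, Hopf maps $i\colon A\to P$ and $j\colon A\to Q$, and a Hopf retraction $\pi$ of $j$. We assume that (2.1) holds in $P$ for $y\in A$, and in $Q$ for $x\in A$. Put
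$$D=(P\bowtie Q)/(i(a)-j(a):a\in A).$$

Drinfeld's construction of $U_q(\mathfrak g)$ from its Borel subalgebras is an example. Now let $(H,R)$ be quasitriangular, and let $C,B$ be dually paired Hopf algebras in $H\text{-}\mathbf{Mod}$, with coproducts $c^1\otimes c^2$ and $b^1\otimes b^2$. By [La1, Proposition 3.5.1], $\operatorname{Drin}_H(C,B)=C\otimes H\otimes B$ is generated by $C$, $H$ and $B^{\rm op}$, with
$$hc=(h_{(1)}\triangleright c)h_{(2)},\qquad hb=(h_{(2)}\triangleright b)h_{(1)},\tag{2.3}$$
$$b^2R^{(1)}c^2\operatorname{ev}(c^1,R^{(2)}\triangleright b^1)=c^1R^{(2)}b^1\operatorname{ev}(R^{(1)}\triangleright c^2,b^2),\tag{2.4}$$
$$\Delta b=R^{(2)}\triangleright b^1\otimes b^2R^{(1)},\qquad \Delta c=c^1R^{(2)}\otimes R^{(1)}\triangleright c^2.$$
In $\operatorname{Heis}_H(C,B)$, the right hand side of (2.4) is replaced by $cb$.

**Proposition 2.2.2.** *If $B$ is a locally finite $H$-module, then $\operatorname{Drin}_H(C,B)$ is a Hopf algebra $D$ as in Setting 2.2.1.*

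*Proof.* Let $P=CH$ and $A=(H^\circ)^{\rm cop}$, and write $\langle a,h\rangle$ for evaluation. Put $i(a)=S(R^{(1)})\langle a,R^{(2)}\rangle$. The $R$-matrix axioms say that $i$ is a Hopf map and that (2.1) holds for $y\in A$, $x\in H$. Hence $\langle a,i(a')\rangle$ is a coquasitriangular structure on $A$.

Local finiteness gives a right $A$-coaction on $B$, defined by $b^{[0]}\langle b^{[1]},h\rangle=Sh\triangleright b$. It satisfies $b^{[0]}\otimes i(b^{[1]})=R^{(2)}\triangleright b\otimes R^{(1)}$. So the Yetter–Drinfeld structure underlying the bosonization $BH$ comes from this coaction, and we may bosonize over $A$ instead. This gives a Hopf algebra $Q=B^{\rm op}\otimes A$ with
$$ab=(i(a_{(2)})\triangleright b)a_{(1)},\qquad \Delta b=b^{1[0]}\otimes b^2b^{1[1]}.$$
It has a retraction $\pi$ onto $A$ and a Hopf map to $BH$.

Define $\tau_0(ba,ch)=\operatorname{ev}(c,b)\langle a,h\rangle$, and put $f_y=\tau_0(y,-)\in P^*$. The coproduct of $P$ gives $f_af_{a'}=f_{aa'}$, $f_bf_{b'}=f_{bb'}$, $f_bf_a=f_{ba}$, and
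$$(f_af_b)(ch)=\langle a,R^{(2)}h\rangle\operatorname{ev}(R^{(1)}\triangleright c,b)=\langle a_{(1)},h\rangle\operatorname{ev}(c,i(a_{(2)})\triangleright b)=f_{ab}(ch).$$
This is the first pairing axiom. The second may now be checked on generators $y$. It is clear for $y=a$. For $y=b$, $x=ch$ and $x'=c'h'$, both sides equal $\operatorname{ev}(c,b^2)\operatorname{ev}(h\triangleright c',b^1)\varepsilon(h')$.

For the pairs $(y,x)=(a,c)$ and $(b,h)$, relation (2.1) is (2.3). For $(b,c)$ it is (2.4). In general, the relation for $(yy',x)$ follows from those for $(y,x_{(1)})$ and $(y',x_{(2)})$. Likewise the relation for $(y,xx')$ follows from those for $(y_{(2)},x)$ and $(y_{(1)},x')$. Since $\Delta C\subset P\otimes C$, we obtain (2.1) successively on $A\otimes P$, $Q\otimes H$, $Q\otimes C$ and $Q\otimes P$. The first of these steps takes place in $P$. For $x\in A$, the relation holds in $Q$ by coquasitriangularity and the formula for $ab$.

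We thus have a Hopf map $D\to\operatorname{Drin}_H(C,B)$. It is bijective, because $D$ is spanned by $PB$ and the target is $P\otimes B$. ∎

### 2.3. The Classification of Twists

**Definition 2.3.1.** A *gluing datum* in Setting 2.2.1 consists of:

- Galois objects $X$ of $P$ and $Y$ of $Q$;
- an identification of their pullbacks to $A$ with one Galois object $T$, giving maps $i\colon T\to X$ and $j\colon T\to Y$;
- a skew pairing $\tau\colon Q^Y\otimes P^X\to k$ such that (2.2) holds in $X$ for $y\in T$, and in $Y$ for $x\in T$.

By Lemma 2.1.1, the last condition says that $\tau$ takes prescribed values on $A^T\otimes P^X$ and on $Q^Y\otimes A^T$.

**Theorem 2.3.2.** *Given a gluing datum, let $Z$ be the algebra generated by $X$ and $Y$, subject to (2.2) and $i(t)=j(t)$ for $t\in T$. Then $Z\cong X\otimes_TY$ is a $D$-Galois object. This construction is a bijection between isomorphism classes of gluing data and of $D$-Galois objects.*

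*Proof.* Let $\tilde Z=X\otimes Y$ be the $(P\bowtie Q)$-Galois object defined by $\tau$, and put $d(t)=i(t)-j(t)$. Solving (2.2) for $yx$ gives
$$yx=\tau_0^{-1}(y_{(-1)},x_{(-1)})\,x_{(0)}y_{(0)}\,\tau(y_{(1)},x_{(1)}).$$
For $x=i(t)$, this reads $y\,i(t)=\sum i(t')y'$. The condition in $Y$ gives $y\,j(t)=\sum j(t')y'$ with the same tensor $\sum t'\otimes y'$. Hence $Yd(T)\subset d(T)Y$. In the same way $d(T)X\subset Xd(T)$. So the ideal generated by $d(T)$ is $Xd(T)Y$, and $Z=X\otimes_TY$.

Through $\pi$, the space $Y$ is a relative Hopf module over the Galois object $T$. It is therefore a free $T$-module, and $Z\neq0$. The coaction descends to $Z\to D\otimes Z$, since it sends $d(t)$ to $t_{(-1)}\otimes d(t_{(0)})$.

The inverse of the Galois map of $\tilde Z$ is $u\otimes z\mapsto u^{[1]}\otimes u^{[2]}z$, where $u\mapsto u^{[1]}\otimes u^{[2]}$ is an algebra map $P\bowtie Q\to\tilde Z\otimes\tilde Z^{\rm op}$. On $i(A)$ and on $j(A)$, this algebra map comes from the corresponding map for $T$. It therefore descends to $D\to Z\otimes Z^{\rm op}$. The same formula then inverts the Galois map of $Z$.

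The natural maps from $X$, $Y$ and $T$ to the pullbacks of $Z$ are morphisms of Galois objects, hence isomorphisms. Lemma 2.1.1 recovers $\tau$. So $Z$ determines the datum.

Conversely, let $Z'$ be any $D$-Galois object, with pullbacks $X,Y,T$, and let $\tau$ be given by Lemma 2.1.1. The same lemma, with $G=P$, gives a form on $A^T\otimes P^X$ for which (2.2) holds in $X$, hence in $Z'$. By uniqueness it is the restriction of $\tau$. The argument for $Y$ is the same. So we have a gluing datum, and the resulting morphism $Z\to Z'$ is an isomorphism. ∎

**Example 2.3.3.** In Proposition 2.2.2, take $X=P$ and $Y=Q$. The choice $\tau=\tau_0$ gives $\operatorname{Drin}_H(C,B)$. The choice $\tau(y,x)=\tau_0(\pi y,x)$ turns the right hand side of (2.4) into $cb$, and gives $\operatorname{Heis}_H(C,B)$. This recovers the twisting theorem of [La1] for locally finite $B$.

## 3. Module Categories and Reflections

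Every exact module category comes from a comodule algebra. We enlarge this algebra by reflections, each of which adjoins one missing generator, until it becomes a partial twist.

### 3.1. Nichols Algebras and Chambers

Fix a finite abelian group $\Gamma$ and a free abelian group $\mathbb L$ with finite ordered basis $\mathbf a=(\alpha_i)_{i\in I}$. Fix homomorphisms $\gamma\mapsto g_\gamma\in\Gamma$ and $\gamma\mapsto\chi_\gamma\in\widehat\Gamma$ on $\mathbb L$. Fix also a total order on $\mathbb L$, compatible with addition, in which every $\alpha_i$ is positive.

For a basis $\mathbf b=(\beta_i)$ of $\mathbb L$, write $g_i=g_{\beta_i}$, $\chi_i=\chi_{\beta_i}$ and $q_{ij}=\chi_j(g_i)$. Let $V_{\mathbf b}$ be the Yetter–Drinfeld module with basis vectors $x_i$ of $\Gamma$-degree $g_i$ and character $\chi_i$. Let $\mathfrak B_{\mathbf b}$ be its Nichols algebra and $U_{\mathbf b}=\mathfrak B_{\mathbf b}\#k\Gamma$, so that $\Delta x_i=x_i\otimes1+g_i\otimes x_i$. "Graded" means $\mathbb L$-graded, with $\deg x_i=\beta_i$. We assume that $\mathfrak B_{\mathbf a}$ is finite-dimensional.

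For $j\ne i$, let $m_{ij}$ be the least $m\geq0$ with $(m+1)_{q_{ii}}(1-q_{ii}^mq_{ij}q_{ji})=0$. The *reflection* $s_i\mathbf b=(\beta'_j)$ is given by
$$\beta_i'=-\beta_i,\qquad \beta_j'=\beta_j+m_{ij}\beta_i.$$
A *chamber* is a basis obtained from $\mathbf a$ by reflections. We use two known facts.

**(N1)** [He, HS3] There are finitely many chambers, and $s_is_i\mathbf b=\mathbf b$. Each chamber has a finite set of roots $\Delta_{\mathbf b}\subset\sum\mathbb N\beta_i$, containing the $\beta_i$, with $\Delta_{s_i\mathbf b}=(\Delta_{\mathbf b}\setminus\{\beta_i\})\cup\{-\beta_i\}$. The Hilbert series of $\mathfrak B_{\mathbf b}$ is $\prod_{\beta\in\Delta_{\mathbf b}}h_\beta$. Here $h_\beta=1+t^\beta+\dots+t^{(N_\beta-1)\beta}$, and $N_\beta>1$ is the order of $\chi_\beta(g_\beta)$. In particular, $\dim\mathfrak B_{\mathbf b}$ does not depend on $\mathbf b$.

**(N2)** [HS1, Section 6] The number of graded left coideal subalgebras of $U_{\mathbf a}$ contained in $\mathfrak B_{\mathbf a}$ equals the number of chambers. The reference uses right coideal subalgebras containing $\Gamma$; the antipode passes between the two versions.

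Let $\mathcal C_{\mathbf b}$ be the category of $U_{\mathbf b}$-comodules. A comodule is $\Gamma$-graded, with degree written $|m|$. It carries operators $\partial_j$, of $\Gamma$-degree $g_j^{-1}$, defined by
$$\delta m=|m|\otimes m+\sum_jx_jg_j^{-1}|m|\otimes\partial_jm+\cdots.$$
On tensor products,
$$\partial_j(m\otimes m')=\partial_jm\otimes m'+\chi_j(|m|)\,m\otimes\partial_jm'.\tag{3.1}$$
This identifies $\mathcal C_{\mathbf b}$ with the modules over $U^\vee_{\mathbf b}=(U_{\mathbf b}^*)^{\rm op}$. This Hopf algebra is the bosonization over $\widehat\Gamma$ of the Nichols algebra on the $\partial_j$, whose braiding matrix is $(q_{ji}^{-1})$. We put $\deg\partial_j=-\beta_j$. The socle of a comodule is the common kernel of the $\partial_j$.

### 3.2. Division Algebras and Filtrations

An *algebra over $\mathbf b$* is an algebra in $\mathcal C_{\mathbf b}$, and morphisms are colinear algebra maps. A nonzero algebra is a *division algebra* if it has no proper nonzero costable right ideal.

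Every nonzero subcomodule meets the socle. So an algebra is a division algebra exactly when its socle is a $\Gamma$-graded division algebra. The socle is then a twisted group algebra $k_\psi F$ of a subgroup $F\le\Gamma$, with basis $e_f$.

For $h\in\Gamma$, the *conjugate* ${}^hZ$ is the algebra $Z$ with each $\partial_j$ replaced by $\chi_j(h)\partial_j$.

**Proposition 3.2.1.** *Let $D$ be a finite-dimensional pointed Hopf algebra with group $\Gamma$. Then $\operatorname{gr}D\cong U_{\mathbf a}$ for suitable data as above. The equivalence classes of indecomposable exact $D\text{-}\mathbf{Mod}$-module categories correspond to division algebras over $\mathbf a$, up to isomorphism and conjugation.*

*Proof.* The first claim is Angiono's generation theorem [An]. By [AG], $D$ is a cocycle deformation of $U_{\mathbf a}$, so their comodule categories are monoidally equivalent. Write $Z^D$ for the $D$-comodule algebra corresponding to $Z$.

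By [AM], the indecomposable exact module categories are the categories $Z^D\text{-}\mathbf{Mod}$ with $Z$ a division algebra. By [GM, Theorem 4.2] and [NSS], $Z$ and $Z'$ give equivalent module categories if and only if $Z'\cong X\otimes Z\otimes X^*$ for a one-dimensional comodule $X$. For $X$ of degree $h$, this algebra is ${}^hZ$. ∎

The basic example is $\mathfrak B_{\mathbf b}\#k_\psi F$, in which $e_fx_i=\chi_i(f)x_ie_f$ and $\delta e_f=f\otimes e_f$. As a comodule algebra it is the cotensor product $U_{\mathbf b}\square_{k\Gamma}k_\psi F$. From now on, "coideal subalgebra" means a graded left coideal subalgebra contained in the Nichols algebra.

**Lemma 3.2.2.** *Let $Y$ be a graded algebra over $\mathbf b$ whose socle is $k_\psi F$, placed in degree zero. Then $Y\cong\mathcal K\#k_\psi F$ for a unique coideal subalgebra $\mathcal K\subset\mathfrak B_{\mathbf b}$.*

*Proof.* Some product of operators $\partial_j$ takes any nonzero homogeneous element to a nonzero element of the socle. So all degrees of $Y$ lie in $\sum\mathbb N\beta_j$, and $Y_0$ is the socle. The projection $p\colon Y\to Y_0$ is therefore an algebra map.

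The morphism $(\mathrm{id}\otimes p)\delta\colon Y\to\mathfrak B_{\mathbf b}\#k_\psi F$ is injective on the socle, hence injective. Its image is graded by $\mathbb L\times\Gamma$, and these two gradings separate the spaces $(\mathfrak B_{\mathbf b})_\beta e_f$. The image contains the units $e_f$, so it equals $\mathcal K\#k_\psi F$, where $\mathcal K$ is its intersection with $\mathfrak B_{\mathbf b}$. The construction is canonical, which gives uniqueness. ∎

A *filtration* of a comodule $M$ is a chain of $\Gamma$-graded subspaces $M_{\le\gamma}$, for $\gamma\in\mathbb L$, which arises from some vector space grading and satisfies $\partial_jM_{\le\gamma}\subset M_{\le\gamma-\beta_j}$. For algebras we also require multiplicativity and $1\in M_{\le0}$. Graded objects are regarded as filtered.

**Lemma 3.2.3.** *A division algebra $Z$ over $\mathbf a$, with socle $k_\psi F$, has a unique filtration such that the socle of $\operatorname{gr}Z$ lies in degree zero. For this filtration, $\operatorname{gr}Z\cong\mathcal K\#k_\psi F$. Conversely, a filtered algebra over $\mathbf a$ with such an associated graded algebra is a division algebra.*

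*Proof.* For any algebra $Z$ over $\mathbf a$, put $Z_{\le\gamma}=\delta^{-1}((U_{\mathbf a})_{\le\gamma}\otimes Z)$. This is the common kernel of the homogeneous elements of $U_{\mathbf a}^\vee$ of degree $<-\gamma$. It defines an algebra filtration with $Z_{<0}=0$ and $Z_{\le0}=\operatorname{soc}Z$.

An element of $Z_{\le\gamma}\setminus Z_{<\gamma}$ is sent to a nonzero element of $Z_{\le0}$ by some operator of degree $-\gamma$. Hence $\operatorname{soc}\operatorname{gr}Z=\operatorname{gr}_0Z=\operatorname{soc}Z$. If $Z$ is a division algebra, Lemma 3.2.2 applies.

Now take any filtration for which the socle of $\operatorname{gr}Z$ lies in degree zero. Then $\operatorname{gr}Z$ has no negative degrees, so operators of degree $<-\gamma$ kill $Z_{\le\gamma}$. An element of $Z_{\le\gamma}\setminus Z_{<\gamma}$ is not killed by all operators of degree $-\gamma$, because its symbol generates a submodule that meets the socle. So this filtration is the one above. This proves uniqueness, and the converse follows from $\operatorname{soc}Z=\operatorname{gr}_0Z$. ∎

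We call $\mathcal K$ the *leading term* of $Z$.

### 3.3. Reflections of Comodule Algebras

Fix $\mathbf b$ and $i$. Put $N=N_{\beta_i}$ and $B_i=k[x_i]/(x_i^N)\subset\mathfrak B_{\mathbf b}$. This is an algebra over $\mathbf b$.

**Proposition 3.3.1.** *The functor $\omega(M)=\ker(\partial_i|_M)$ is a monoidal equivalence from $B_i$-bimodules in $\mathcal C_{\mathbf b}$ to $\mathcal C_{s_i\mathbf b}$. The operators on $\omega(M)$ are*
$$\partial_i'm=\chi_i(|m|)^{-1}mx_i-x_im,\qquad \partial_j'=\partial_i^{m_{ij}}\partial_j\quad(j\ne i).\tag{3.2}$$
*Moreover, $M=\bigoplus_{n<N}x_i^n\,\omega(M)$.*

*Proof.* Let $\mathsf l$ and $\mathsf r$ denote left and right multiplication by $x_i$. By (3.1),
$$\partial_j\mathsf l=q_{ij}\mathsf l\partial_j+\delta_{ij},\qquad \partial_j\mathsf r=\mathsf r\partial_j+\delta_{ij}\chi_i.$$
So bimodules are modules over a graded algebra $\mathcal A$ generated by $U^\vee_{\mathbf b}$, $\mathsf l$ and $\mathsf r$, with $\deg\mathsf l=\deg\mathsf r=\beta_i$. The forgetful functor to vector spaces is represented by the free bimodule $B_i\otimes U_{\mathbf b}^\vee\otimes B_i$. Hence $\dim\mathcal A=N^2\dim U_{\mathbf b}$.

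The elements $\mathsf l$ and $\partial_i$ satisfy $\partial_i\mathsf l-q_{ii}\mathsf l\partial_i=1$ and $\mathsf l^N=\partial_i^N=0$. These relations define the Heisenberg double of $B_i$. It has dimension at most $N^2$ and acts irreducibly on $B_i$, so it is a matrix algebra of size $N$, with homogeneous matrix units.

This gives the decomposition of $M$. It also gives $\omega(M)=eM$ for an idempotent $e$ of degree zero. Thus $\omega$ is an equivalence onto the modules over $U'=e\mathcal Ae$, and $\dim U'=\dim U_{\mathbf b}$. Next,
$$M\otimes_{B_i}M'=M\otimes\omega(M')=B_i\otimes\omega(M)\otimes\omega(M'),$$
so the natural map $\omega(M)\otimes\omega(M')\to\omega(M\otimes_{B_i}M')$ is bijective. Hence $U'$ is a bialgebra. It contains $k\widehat\Gamma$.

The braided commutator $z_n=(\operatorname{ad}_c\partial_i)^n\partial_j$ is congruent to $\partial_i^n\partial_j$ modulo $U^\vee_{\mathbf b}\partial_i$. It is nonzero exactly when $n\le m_{ij}$. It lies in the algebra of coinvariants for the projection of the Nichols algebra onto $k[\partial_i]$, and the Nichols algebra is the tensor product of these coinvariants with $k[\partial_i]$ (see [HS3]). Therefore
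$$\partial_i^n\partial_j\in U^\vee_{\mathbf b}\partial_i\iff n>m_{ij}.$$
So $\partial_j'$ preserves $\omega(M)$ for $j\neq i$, and it is nonzero on the free bimodule generated by $U^\vee_{\mathbf b}/U^\vee_{\mathbf b}\partial_i$. The displayed commutation relations show that $\partial_i'$ preserves $\omega(M)$. It is nonzero on $1\otimes1\in B_i\otimes B_i$.

For $m\in\omega(M)$ and $m'\in\omega(M')$ we have
$$\partial_j'(m\otimes m')=\partial'_jm\otimes m'+\chi_{\beta'_j}(|m|)\,m\otimes\partial_j'm'.$$
For $j\ne i$, this follows by applying $\partial_i^{m_{ij}}$ to (3.1). For $j=i$, it follows from $mx_i\otimes m'=m\otimes x_im'$. Also, $\partial_j'$ has degree $-\beta_j'$ and $\Gamma$-degree $g_{\beta_j'}^{-1}$.

We obtain a graded bialgebra map to $U'$ from the bosonized tensor algebra on the $\partial_j'$. Its kernel is a biideal. It is graded by word length because $(\beta_j')$ is a basis, and it vanishes in lengths zero and one. So it lies in the ideal defining $U^\vee_{s_i\mathbf b}$, and the image has dimension at least $\dim U_{s_i\mathbf b}$. By (N1), this equals $\dim U'$. Hence $U'\cong U^\vee_{s_i\mathbf b}$ as graded bialgebras. ∎

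We now apply this to $s_i\mathbf b$, whose reflection at $i$ is $\mathbf b$. Primes refer to $s_i\mathbf b$.

**Corollary 3.3.2.** *There is an equivalence $\Psi_i$ from algebras over $\mathbf b$ to algebras over $s_i\mathbf b$ equipped with a morphism from $B'_i$. If $v$ is the image of $x_i'$, then*
$$\Psi_iZ=\bigoplus_{n<N}v^nZ,\qquad Z=\ker\partial_i',\qquad\deg v=-\beta_i.$$
*The same holds for graded algebras and for filtered algebras. The functor $\Psi_i$ commutes with $\operatorname{gr}$ and with conjugation.*

*Proof.* Algebras in the category of $B_i'$-bimodules are algebras with a morphism from $B_i'$. This gives the first claim.

The algebra $\mathcal A$ is a matrix algebra over $U'$ with homogeneous matrix units. So the equivalence matches graded modules, matches filtered modules, and commutes with $\operatorname{gr}$. The filtration of $\Psi_iZ$ is $\sum_nv^nZ_{\le\gamma+n\beta_i}$. It is multiplicative if and only if that of $Z$ is, since $(v^nz)(v^{n'}z')=(\mathsf l^n\mathsf r^{n'}z)z'$.

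Finally, rescale each $\partial_j'$ by $\chi_j'(h)$, and rescale $v$ by $\chi_i'(h)^{-1}$. By (3.2), this rescales each operator $\partial_j$ of $Z$ by $\chi_j(h)$. ∎

**Lemma 3.3.3.** *Let $\mathcal K\subset\mathfrak B_{\mathbf b}$ be a coideal subalgebra with $x_i\notin\mathcal K$. Then $\Psi_i\mathcal K$ is isomorphic to a coideal subalgebra $\mathcal K'\subset\mathfrak B_{s_i\mathbf b}$, and $\Psi_i(\mathcal K\#k_\psi F)\cong\mathcal K'\#k_\psi F$.*

*Proof.* Put $Z=\mathcal K\#k_\psi F$ and $Y=\Psi_iZ$. We show that $\operatorname{soc}Y=k_\psi F$.

For $j\ne i$, the degree $-\beta_j'$ has a negative $\beta_j$-coordinate, so it does not occur in $Y$. Hence $\partial_j'e_f=0$. Also $\partial_i'e_f=0$, so $k_\psi F\subset\operatorname{soc}Y$.

Conversely, let $y\ne0$ in $\operatorname{soc}Y$ be homogeneous for both gradings. Then $y\in Z$. By (3.2), the elements $\partial_i^ny$ lie in the subalgebra generated by $y$ and $v$. That subalgebra is killed by $\partial_j'$ for $j\neq i$. So the elements $\partial_i^ny$ are killed by $\partial_j$ for $j\neq i$.

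Take $n$ maximal with $\partial_i^ny\ne0$. Then $\partial_i^ny\in\operatorname{soc}Z$. If $n\ge1$, then $\partial_i^{n-1}y$ is a nonzero element of $Z$ of degree $\beta_i$, contradicting $x_i\notin\mathcal K$. So $y\in k_\psi F$.

Now apply Lemma 3.2.2 to $Y$ and to its subalgebra $\Psi_i\mathcal K$, and compare dimensions. ∎

We can therefore iterate. Start with a coideal subalgebra $\mathcal K_0=\mathcal K\subset\mathfrak B_{\mathbf a}$ and with $\mathbf b_0=\mathbf a$. If $\mathcal K_n\neq\mathfrak B_{\mathbf b_n}$, let $i$ be the least index with $x_i\notin\mathcal K_n$. Let $\gamma_{n+1}$ be the $i$-th element of $\mathbf b_n$, and put
$$\mathbf b_{n+1}=s_i\mathbf b_n,\qquad \mathcal K_{n+1}=\Psi_i\mathcal K_n.$$
The dimension grows at each step and is bounded by (N1). So the process ends at a chamber $\mathbf b(\mathcal K)$, with the whole Nichols algebra. Let $\Psi_{\mathcal K}$ be the composite of the functors used.

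**Lemma 3.3.4.** *All the $\gamma_n$ are positive. The negative elements of $\Delta_{\mathbf b_n}$ are $-\gamma_1,\dots,-\gamma_n$.*

*Proof.* Assume both claims up to $n$. The Hilbert series of $\mathcal K_n$ is that of $\mathcal K$ multiplied by $h_{-\gamma_1}\cdots h_{-\gamma_n}$. If the $i$-th element of $\mathbf b_n$ is negative, it equals some $-\gamma_s$. It then occurs as a degree of $\mathcal K_n$, so $x_i\in\mathcal K_n$. Hence $\gamma_{n+1}>0$, and (N1) completes the induction. ∎

### 3.4. Partial Twists

**Definition 3.4.1.** A *partial twist* over $\mathbf b$ is a division algebra $Y$ over $\mathbf b$, with socle $k_\psi F$, such that $\dim Y=|F|\dim\mathfrak B_{\mathbf b}$. It is *admissible* if it has a filtration with $\operatorname{gr}Y\cong\mathfrak B_{\mathbf b}\#k_\psi F$.

By Lemma 3.2.3, every partial twist over $\mathbf a$ is admissible. Put
$$\Lambda(F,\psi)=\{\gamma\in\mathbb L:\ g_\gamma\in F,\ \ e_fe_{g_\gamma}=\chi_\gamma(f)e_{g_\gamma}e_f\text{ for all }f\in F\}.\tag{3.3}$$
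Taking $f=g_\gamma$ shows that $\chi_\gamma(g_\gamma)=1$ for all $\gamma\in\Lambda(F,\psi)$. Fix a set $\mathcal M$ of monomials in the $x_i$ that forms a basis of $\mathfrak B_{\mathbf b}$.

**Lemma 3.4.2.** *Let $Y$ be an algebra over $\mathbf b$ whose socle contains $k_\psi F$. Suppose that elements $v_i\in Y$ satisfy*
$$\delta v_i=x_i\otimes1+g_i\otimes v_i,\qquad e_fv_i=\chi_i(f)v_ie_f.\tag{3.4}$$
*Then the elements $m(v)e_f$, for $m\in\mathcal M$ and $f\in F$, are linearly independent. Their span meets the socle in $k_\psi F$. A partial twist has unique elements $v_i$ satisfying (3.4).*

*Proof.* Take a nontrivial linear combination, and let $n$ be the greatest word length in it. Its part of length $n$ is nonzero in $\mathfrak B_{\mathbf b}\#k_\psi F$. So some product of $n$ operators $\partial_j$ sends this part to a nonzero element of $k_\psi F$. The same product kills all shorter words. This proves the first two claims.

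Let $Y$ be a partial twist, and choose a $\Gamma$-graded linear projection $p$ onto its socle. The colinear map
$$\theta=(\mathrm{id}\otimes p)\delta\colon Y\to\mathfrak B_{\mathbf b}\#k_\psi F$$
is injective on the socle, hence bijective by dimension. The element
$$v_i=|F|^{-1}\sum_f\chi_i(f)^{-1}e_f\,\theta^{-1}(x_i)\,e_f^{-1}\tag{3.5}$$
satisfies (3.4). The difference of two solutions lies in the socle, and it can be nonzero only if $\beta_i\in\Lambda(F,\psi)$. This is excluded because $q_{ii}\ne1$. ∎

If $F=\Gamma$, then $\theta^{-1}$ is convolution invertible, since it is so on the coradical. So the partial twists with $F=\Gamma$ are exactly the 2-cocycle twists of $U_{\mathbf b}$.

The next lemma allows us to undo the reflections.

**Lemma 3.4.3.** *Let $Y$ be a filtered algebra over $\mathbf b$ with $\operatorname{gr}Y\cong\mathfrak B_{\mathbf b}\#k_\psi F$.*

*(a) $Y$ is a partial twist with socle $k_\psi F$, and this socle meets $Y_{<0}$ trivially. The space $Y_{\le\gamma}$ is spanned by the monomials in the $v_i$ of degree at most $\gamma$, multiplied by the $e_f$. In particular, the filtration is unique.*

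*(b) Let $\mathcal E$ be a graded algebra over $\mathbf b$ with $\mathcal E_0=k$ and all other degrees negative. There is exactly one filtered morphism $\mathcal E\to Y$.*

*Proof.* Choose a $\Gamma$-graded linear map $p\colon Y\to k_\psi F$ which vanishes on $Y_{<0}$ and induces the identity on $\operatorname{gr}_0Y$. Then $\theta=(\mathrm{id}\otimes p)\delta$ is a filtered colinear map $Y\to\mathfrak B_{\mathbf b}\#k_\psi F$, and $\operatorname{gr}\theta$ is the given isomorphism. So $\theta$ is an isomorphism of filtered comodules.

(a) It follows that the socle of $Y$ lies in $Y_{\le0}$ and maps isomorphically onto $\operatorname{gr}_0Y$. So $Y$ is a partial twist. By (3.5), $v_i$ lies in $Y_{\le\beta_i}$ and has symbol $x_i$. These symbols and the $e_f$ generate $\operatorname{gr}Y$, which gives the description of the filtration.

(b) Since $\theta$ identifies $Y$ with a coinduced comodule, composition with $p$ identifies filtered colinear maps $X\to Y$ with $\Gamma$-graded linear maps $X\to k_\psi F$ that vanish on $X_{<0}$. For $X=\mathcal E$, and for $X=\mathcal E\otimes\mathcal E$, there is thus exactly one filtered colinear map sending $1$ to $1$.

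Let $\iota$ be this map for $\mathcal E$. Then $a\otimes a'\mapsto\iota(aa')$ and $a\otimes a'\mapsto\iota(a)\iota(a')$ are both such maps for $\mathcal E\otimes\mathcal E$. Hence they agree, and $\iota$ is multiplicative. ∎

### 3.5. The Classification of Module Categories

**Theorem 3.5.1.** *The map $\mathcal K\mapsto\mathbf b(\mathcal K)$ is a bijection from coideal subalgebras of $\mathfrak B_{\mathbf a}$ to chambers. For each $\mathcal K$, the functor $\Psi_{\mathcal K}$ induces a bijection between the isomorphism classes of*

- *division algebras over $\mathbf a$ with leading term $\mathcal K$, and*
- *admissible partial twists over $\mathbf b(\mathcal K)$.*

*This bijection preserves socles and commutes with conjugation.*

*Consequently, for $D$ as in Proposition 3.2.1, the indecomposable exact $D\text{-}\mathbf{Mod}$-module categories correspond bijectively to pairs $(\mathbf b,Y)$. Here $\mathbf b$ is a chamber, and $Y$ is an admissible partial twist over $\mathbf b$, taken up to isomorphism and conjugation.*

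*Proof.* Put $\mathbf b=\mathbf b(\mathcal K)$, $\Psi=\Psi_{\mathcal K}$ and $\mathcal E=\Psi(k)$. The Hilbert series of $\mathcal E$ is $\prod_nh_{-\gamma_n}$. By Lemma 3.3.4, $\mathcal E$ satisfies the hypothesis of Lemma 3.4.3(b).

Each $\Psi_i$ takes algebras under a given algebra $Z_0$ equivalently to algebras under $\Psi_iZ_0$. Iterating Corollary 3.3.2, we see that $\Psi$ is an equivalence from filtered algebras over $\mathbf a$ to filtered algebras over $\mathbf b$ with a filtered morphism from $\mathcal E$. The same holds for graded algebras. By Lemma 3.3.3,
$$\Psi(\mathcal K\#k_\psi F)\cong\mathfrak B_{\mathbf b}\#k_\psi F.\tag{3.6}$$

Let $Z$ be a division algebra with leading term $\mathcal K$, filtered as in Lemma 3.2.3. Since $\Psi$ commutes with $\operatorname{gr}$, (3.6) and Lemma 3.4.3(a) show that $\Psi Z$ is an admissible partial twist with the same socle.

Conversely, let $Y$ be an admissible partial twist. By Lemma 3.4.3, its filtration and its filtered morphism from $\mathcal E$ are unique. So $Y\cong\Psi Z$ for a filtered algebra $Z$ over $\mathbf a$, and $Y$ determines $Z$ up to isomorphism. By (3.6),
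$$\Psi(\operatorname{gr}Z)\cong\operatorname{gr}Y\cong\Psi(\mathcal K\#k_\psi F).$$
This isomorphism respects the morphisms from $\mathcal E$, by Lemma 3.4.3(b) applied to $\operatorname{gr}Y$. Hence $\operatorname{gr}Z\cong\mathcal K\#k_\psi F$. By Lemma 3.2.3, $Z$ is a division algebra with leading term $\mathcal K$, and it carries its canonical filtration. This proves the bijection for fixed $\mathcal K$.

Conjugation preserves leading terms, and it commutes with $\Psi$ by Corollary 3.3.2.

It remains to treat $\mathcal K\mapsto\mathbf b(\mathcal K)$. By Lemma 3.3.4, the chamber $\mathbf b$ determines the set of the $\gamma_n$, and so it determines the Hilbert series of $\mathcal K$. This series determines every choice made in the iteration. So two coideal subalgebras with the same chamber have the same functor $\Psi$, and both are sent to $\mathfrak B_{\mathbf b}$. By Lemma 3.4.3(b) they are isomorphic as graded algebras over $\mathbf a$, and by Lemma 3.2.2 they are equal. The map is thus injective, and by (N2) it is bijective.

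The last assertion now follows from Proposition 3.2.1. ∎

The inverse construction is concrete. The algebra $Z$ is the subalgebra of $Y$ obtained by taking successive kernels of the operators $\partial_i$, and its coaction is given by (3.2).

## 4. Explicit Presentations

We now determine the admissible partial twists in Cartan type, and then specialize to small quantum groups.

### 4.1. Nichols Algebras of Cartan Type

**Setting 4.1.1.** Assume that $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type. Write $i\sim j$ if $i$ and $j$ lie in the same connected component. Assume that each $q_{ii}\neq1$ has odd order, prime to 3 in components of type $G_2$. Assume also that
$$q_{ii}^{1-a_{ij}}q_{jj}\ne1\qquad\text{for } i\sim j,\ i\ne j.\tag{4.1}$$

If $d_i\in\{1,2,3\}$ symmetrize a component, then $(1-a_{ij})d_i+d_j\le7$. So (4.1) is automatic when the orders exceed 7. By the classification theorem of [AS], Setting 4.1.1 includes every finite-dimensional pointed Hopf algebra with abelian group $\Gamma$ such that all prime divisors of $|\Gamma|$ exceed 7.

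The function $\gamma\mapsto\chi_\gamma(g_\gamma)$ is invariant under the Weyl group $W$ of $(a_{ij})$. So the chambers are the bases $w\mathbf a$ for $w\in W$, and each of them satisfies the same assumptions.

Fix $\mathbf b=w\mathbf a$. For a component $J$, let $T_J$ be the tensor algebra on the $x_i$ with $i\in J$. Let $I_J\subset T_J$ be the ideal generated by the Serre elements $(\operatorname{ad}_cx_i)^{1-a_{ij}}x_j$, which are primitive. We use the following facts [AS, Theorems 2.6 and 5.1].

- The algebra $T_J/I_J$ has a PBW basis in root vectors $x_\alpha$.
- The powers $x_\alpha^{N_\alpha}$ generate a braided Hopf subalgebra of $T_J/I_J$. Such a power $z$, of degree $\gamma$, satisfies $x_jz=\chi_\gamma(g_j)zx_j$ for $j\in J$.
- The Nichols algebra is defined by the Serre elements together with the set
$$\mathcal R=\{x_\alpha^{N_\alpha}:\alpha\text{ a positive root}\}\cup\{x_ix_j-q_{ij}x_jx_i:\ i<j,\ i\not\sim j\}.$$

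The elements of $\mathcal R$ have degrees $N_\alpha w\alpha$ and $w(\alpha_i+\alpha_j)$, respectively.

Let $\lambda=(\lambda_r)_{r\in\mathcal R}$ be scalars with $\lambda_r=0$ unless $\deg r\in\Lambda(F,\psi)$. Define $Y(w,F,\psi,\lambda)$ as the algebra generated by $k_\psi F$ and elements $v_i$, subject to $e_fv_i=\chi_i(f)v_ie_f$, the Serre relations, and
$$r(v)=\lambda_r\,e_{g_{\deg r}}\qquad(r\in\mathcal R).\tag{4.2}$$

**Theorem 4.1.2.** *In Setting 4.1.1, the partial twists over $w\mathbf a$ with socle $k_\psi F$ are exactly the algebras $Y(w,F,\psi,\lambda)$, with coaction (3.4). Such an algebra is admissible if and only if $\lambda_r=0$ whenever $\deg r<0$.*

*Hence the indecomposable exact $D\text{-}\mathbf{Mod}$-module categories are parametrized by $w\in W$, a subgroup $F\le\Gamma$, a class $[\psi]\in H^2(F,k^\times)$, and arbitrary scalars*
$$\lambda_r\in k\qquad\text{for those }r\in\mathcal R\text{ with }\deg r\in\Lambda(F,\psi)\text{ and }\deg r>0.$$
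*The only identifications are the rescalings $\lambda_r\mapsto\phi(g_{\deg r})\chi_{\deg r}(h)\lambda_r$, for $\phi\in\widehat\Gamma$ and $h\in\Gamma$.*

*Proof.* Write $\Lambda=\Lambda(F,\psi)$ and $Y=Y(w,F,\psi,\lambda)$.

*Step 1: the cross relations.* First impose only the relations with $k_\psi F$ and the relations
$$v_iv_j-q_{ij}v_jv_i=\lambda_{ij}e_{g_ig_j}\qquad(i\not\sim j),$$
where $\lambda_{ji}=-q_{ji}\lambda_{ij}$. Order the components as $J_1,\dots,J_s$ and apply the diamond lemma.

The overlap $e_fv_iv_j$ resolves by (3.3). For $i,j,l$ in three different components, both reductions of $v_iv_jv_l$ give
$$q_{ij}q_{il}q_{jl}\,v_lv_jv_i+\lambda_{jl}\,v_ie_{g_jg_l}+q_{ij}\lambda_{il}\,v_je_{g_ig_l}+q_{il}q_{jl}\lambda_{ij}\,v_le_{g_ig_j}.$$
The other overlaps resolve trivially. So the resulting algebra is $T_{J_1}\otimes\dots\otimes T_{J_s}\otimes k_\psi F$ as a vector space.

*Step 2: the Serre relations.* For $r\in T_J$ of degree $\gamma$, define $\rho_i(r)$ by the braided coproduct $\Delta r=r\otimes1+\sum_i\rho_i(r)\otimes x_i+\cdots$. For $j\notin J$, moving $v_j$ through a monomial gives
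$$v_jr-\chi_\gamma(g_j)\,rv_j=\sum_{i\in J}\lambda_{ji}\,\chi_{\gamma-\beta_i}(g_j)\,\rho_i(r)\,e_{g_ig_j}.\tag{4.3}$$
Each $\rho_i$ preserves $I_J$, since $I_J$ is a graded coideal with no terms of length one. By (4.3), the sum of the subspaces $T_{J_1}\otimes\dots\otimes I_J\otimes\dots\otimes T_{J_s}\otimes k_\psi F$ is a two-sided ideal. The quotient by it is
$$\hat Y=T_{J_1}/I_{J_1}\otimes\dots\otimes T_{J_s}/I_{J_s}\otimes k_\psi F.$$

*Step 3: the power relations.* Let $z=x_\alpha^{N_\alpha}$, of degree $\gamma$. It lies in a graded Hopf subalgebra with no terms of length one, so $\rho_i(z)=0$ modulo $I_J$. By (4.3) and the facts recalled above, in $\hat Y$ we have
$$v_jz=\chi_\gamma(g_j)zv_j\ \text{ for all }j,\qquad e_fz=\chi_\gamma(f)ze_f.$$
We also have $\chi_\gamma(g_j)\chi_j(g_\gamma)=1$ for all $j$. So if $\gamma\in\Lambda$, then $e_{g_\gamma}$ satisfies the same commutation rules as $z$.

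Put $\zeta_z=ze_{g_\gamma}^{-1}$ if $\gamma\in\Lambda$; this element is central. Otherwise put $\zeta_z=z$; this element is normal. By the PBW theorem, the $\zeta_z$ generate a quantum polynomial ring, over which $\hat Y$ is free of rank $|F|\dim\mathfrak B_{\mathbf b}$. The assignment $\zeta_z\mapsto\lambda_z$ is a character of this ring, and the elements $\zeta_z-\lambda_z$ are normal in $\hat Y$. The quotient by them is $Y$. Therefore $\dim Y=|F|\dim\mathfrak B_{\mathbf b}$, and $k_\psi F$ embeds in $Y$.

*Step 4: the coaction.* Suppose that $\delta$ is given on generators by (3.4). Serre elements and cross commutators are primitive and vanish in $\mathfrak B_{\mathbf b}$. The Hopf subalgebra generated by the powers maps to $\mathfrak B_{\mathbf b}$ through the counit. Hence
$$\delta(r(v))=g_{\deg r}\otimes r(v)\tag{4.4}$$
for every Serre element $r$ and, once the Serre relations hold, for every $r\in\mathcal R$. So $\delta$ is well defined on $Y$. By Lemma 3.4.2, $Y$ is a partial twist.

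*Step 5: there are no others.* Let $Y'$ be a partial twist, with generators $v_i$ as in Lemma 3.4.2. If (4.4) holds for $r$, then $r(v)$ lies in the socle and has $\Gamma$-degree $g_{\deg r}$. Conjugation by $F$ acts on it through $\chi_{\deg r}$. So it is a multiple of $e_{g_{\deg r}}$, and it is zero unless $\deg r\in\Lambda$.

For a Serre element of degree $\gamma$, we have $\chi_\gamma(g_\gamma)=q_{ii}^{1-a_{ij}}q_{jj}\ne1$, so $\gamma\notin\Lambda$. The Serre relations therefore hold in $Y'$. Then (4.2) holds for a unique $\lambda$. The resulting map $Y\to Y'$ is surjective, and hence bijective.

*Step 6: admissibility.* If $Y$ is admissible and $\deg r<0$, then $r(v)$ lies in the socle and in $Y_{<0}$. By Lemma 3.4.3(a), $\lambda_r=0$.

Conversely, assume that $\lambda_r\ne0$ only when $\deg r>0$. Let $Y_{\le\gamma}$ be spanned by the basis elements $m(v)e_f$ with $m\in\mathcal M$ and $\deg m\le\gamma$. In the tensor algebra, a monomial of degree $\gamma$ is a combination of elements of $\mathcal M$ and of products $arb$, where $r$ is a defining relation, all of degree $\gamma$. In $Y$, each such product is zero, or is a multiple of $abe_f$, which is shorter and has smaller degree.

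By induction on length, every monomial of degree $\gamma$ lies in $Y_{\le\gamma}$. So we have an algebra filtration, compatible with the $\partial_j$. The symbols of the generators satisfy the relations of $\mathfrak B_{\mathbf b}\#k_\psi F$ and generate $\operatorname{gr}Y$. Comparing dimensions shows that $Y$ is admissible.

*Step 7: identifications.* Fix one cocycle $\psi$ in each class. An isomorphism of partial twists preserves the $v_i$, and it rescales the $e_f$ by a character of $F$. Conjugation by $h$ replaces $v_i$ by $\chi_i(h)^{-1}v_i$. These two operations give exactly the stated rescalings. Theorem 3.5.1 finishes the proof. ∎

### 4.2. The Small Quantum Groups

Let $\mathfrak g$ be a simple Lie algebra, with root system $\Phi$ and Weyl group $W$. Normalize the form so that short roots have square length 2. Let $q$ have odd order $\ell>7$, prime to 3 in type $G_2$. For $\mathfrak{sl}_2$, any odd $\ell>1$ is allowed. The group of $u_q(\mathfrak g)$ is $\Gamma=\{K_\gamma\}\cong\mathbb Z\Phi/\ell\mathbb Z\Phi$.

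The generators in (1.1) correspond to $\mathbb L=\mathbb Z\Phi\oplus\mathbb Z\Phi$, with
$$g_{(\alpha,\alpha')}=K_{\alpha+\alpha'},\qquad \chi_{(\alpha,\alpha')}(K_\gamma)=q^{(\gamma,\alpha-\alpha')}.$$
Setting 4.1.1 holds, with two components and Weyl group $W\times W$. Order $\mathbb L$ lexicographically, giving priority to the first summand. Since $\ell\mathbb L\subset\Lambda(F,\psi)$, Theorem 4.1.2 takes the following form.

**Corollary 4.2.1.** *The indecomposable exact module categories over $u_q(\mathfrak g)\text{-}\mathbf{Mod}$ are parametrized by the following data:*

1. *elements $w,w'\in W$, a subgroup $F\le\Gamma$, and a class $[\psi]\in H^2(F,k^\times)$;*
2. *scalars $\mu_\alpha$ for $\alpha\in\Phi^+\cap w^{-1}\Phi^+$, and $\mu'_\alpha$ for $\alpha\in\Phi^+\cap w'^{-1}\Phi^+$;*
3. *scalars $\lambda_{ij}$ for the pairs $(i,j)$ such that $w\alpha_i\in\Phi^+$, the element $t_{ij}=K_{w\alpha_i+w'\alpha_j}$ lies in $F$, and*
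$$\frac{\psi(K_\gamma,t_{ij})}{\psi(t_{ij},K_\gamma)}=q^{(\gamma,\,w\alpha_i-w'\alpha_j)}\qquad\text{for all }K_\gamma\in F.$$

*Two sets of data give equivalent module categories if and only if they agree in 1 and 2, and their scalars $\lambda_{ij}$ differ by the factors $\phi(t_{ij})q^{(\gamma,w\alpha_i-w'\alpha_j)}$ for some $\phi\in\widehat\Gamma$ and $\gamma\in\mathbb Z\Phi$.*

**Example 4.2.2** (Twisted Heisenberg doubles). The Heisenberg double is a bi-Galois object between $u_q(\mathfrak g)$ and $U_{\mathbf a}$ (see [La1] and [Mas, Theorem 4.3]). So we may take $Z^D=\operatorname{Heis}\square_{U_{\mathbf a}}Z$.

For $w=w'=1$, this algebra is generated by the elements $f\otimes e_f$, $x_i\otimes1+K_i\otimes v_i$ and $y_i\otimes1+K_i\otimes v_i'$. Call them $e_f,v_i,v_i'$ again. They satisfy the Serre relations, $v_\alpha^\ell=\mu_\alpha$, $v_\alpha'^{\,\ell}=\mu'_\alpha$, and
$$v_iv_j'-q^{-(\alpha_i,\alpha_j)}v_j'v_i=\delta_{ij}+\lambda_{ij}e_{K_iK_j}.$$
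The cases with $F=\Gamma$ are all the 2-cocycle twists of $u_q(\mathfrak g)$. Among those with $\psi=1$ and $\mu=\mu'=0$, the Heisenberg double is $\lambda=0$, and $u_q(\mathfrak g)$ itself is $\lambda_{ij}=-\delta_{ij}$.

**Example 4.2.3** (The case $\mathfrak{sl}_2$). Here $W=\{1,s\}$ and $F$ is cyclic, so $\psi=1$. The parameters are as follows.

| $(w,w')$ | Present for every $F$ | Additional parameter |
|---|---|---|
| $(1,1)$ | $\mu,\mu'$ | $\lambda$, if $F=\Gamma$ |
| $(1,s)$ | $\mu$ | $\lambda$, if $F=1$ |
| $(s,1)$ | $\mu'$ | none |
| $(s,s)$ | none | none |

For $(w,w')=(1,s)$ and $F=1$, undoing the reflection gives $Z=k[v]/(v^\ell-\mu)$. Its coaction is $\delta v=(x+cy)\otimes1+K\otimes v$, with $c$ proportional to $\lambda$. Together with the case $(s,1)$, $F=1$, this recovers the family $\mathscr L(\alpha,\beta;\xi)$ of [NSS].
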